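\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[T1]{fontenc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\ba}{\backslash}
\newcommand{\fa}{\mathfrak a}
\newcommand{\F}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\op}{\operatorname}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Vol}{\operatorname{Vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Atoms in the spectrum]{Atoms at and above the bottom of the spectrum in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

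\begin{abstract}
Edwards, Fraczyk, Lee and Oh proved that an infinite volume locally symmetric space
$\Ga\ba X$, with $\Ga$ Zariski dense in a semisimple group without rank one factors,
has no positive Laplace eigenfunction in $L^2$. They asked whether it can have any
$L^2$-eigenfunction. We show that it can: for $\SL_3(\R)$, eigenvalues of infinite
multiplicity occur arbitrarily close to the bottom of the spectrum. We also remove
Zariski density from their theorem, by characterizing the discrete torsion-free
subgroups that admit a positive $L^2$-eigenfunction. In a split or complex group
without rank one factors these are exactly the lattices.
\end{abstract}
\maketitle

\section{Introduction}
For a complete Riemannian manifold $\mathcal M$ with Laplacian $\Delta$, write
$\lambda_0(\mathcal M)$ for the least point of the spectrum of $-\Delta$ on
$L^2(\mathcal M)$. An eigenfunction for this value is called a \emph{base
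eigenfunction}. An $L^2$-eigenfunction is a base eigenfunction exactly when it is a
multiple of a positive function, and it is then unique up to a scalar \cite{Su}.

We consider $\mathcal M=\Ga\ba X$, where $X$ is the symmetric space of a non-compact
connected semisimple real algebraic group $G$, and $\Ga<G$ is discrete and
torsion-free. In rank one, $L^2$-eigenfunctions are common in infinite volume. For
instance, a geometrically finite hyperbolic $(n+1)$-manifold has a positive one as
soon as its critical exponent exceeds $n/2$ \cite{Su}. The known results in higher
rank point the other way. Extending \cite{EO}, Edwards, Fraczyk, Lee and Oh
\cite[Theorem 1.1]{EFLO} proved that there is no \emph{positive} $L^2$-eigenfunction
if $G$ has no rank one factors, $\Ga$ is \emph{Zariski dense} and
$\Vol(\Ga\ba X)=\infty$. Weich and Wolf \cite{WW} excluded tempered joint eigenvalues
of the invariant differential operators when $\Ga$ has a wandering point at infinity.
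Lutsko, Weich and Wolf \cite{LWW} excluded all joint eigenvalues for Borel Anosov
subgroups in higher rank, unless the root system is $A_2$.

We determine what becomes of \cite[Theorem 1.1]{EFLO} when either of the two
italicized conditions is dropped. Whether positivity can be dropped is
\cite[Question 1.1]{EFLO}, and our main theorem answers that question.

\begin{thm}\label{main}
Let $G=\SL_3(\R)$ and $\varepsilon>0$. There is a Zariski dense discrete free
subgroup $\Ga<G$ with $\Vol(\Ga\ba X)=\infty$ such that $-\Delta$ has an eigenvalue
$E$ of infinite multiplicity in $L^2(\Ga\ba X)$, and
$$\lambda_0(\Ga\ba X)<E<\lambda_0(\Ga\ba X)+\varepsilon .$$
\end{thm}

Zariski density, on the other hand, is often unnecessary.

\begin{thm}\label{split}
Suppose that every simple factor of $G$ is split or complex, and has rank at least
two. For any discrete torsion-free subgroup $\Ga<G$, there is a positive Laplace
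eigenfunction in $L^2(\Ga\ba X)$ if and only if $\Vol(\Ga\ba X)<\infty$.
\end{thm}

This is a special case of Theorem \ref{general}, which gives a necessary and
sufficient condition for every $G$ and every $\Ga$. For groups such as $\SO(p,q)$
with $p\ge q+3$, it produces infinite volume examples.

The proof of Theorem \ref{main} starts from the following fact. It disproves, for
$\SL_3(\R)$, the temperedness conjecture of Kim, Minsky and Oh \cite{KMO}, which was
proved in \cite{LWW} for all higher rank root systems other than $A_2$. We have not
found it in the literature.

\begin{thm}\label{nontemp}
There is a Zariski dense Borel Anosov subgroup $\Ga_0<G=\SL_3(\R)$ such that
$L^2(\Ga_0\ba G)$ is not tempered.
\end{thm}

We obtain $\Ga_0$ by deforming the reducible representations of Barbot \cite{Ba}.
Our deformation is that of Bronstein and Davalo \cite{BD} with one sign changed.
Along their deformation lengths increase to second order, by Yao and Zhang
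\cite{YZ}; along ours the critical exponent increases. Non-tempered Zariski dense
subgroups of infinite covolume in $\SO(n,2)$ were found earlier by Fraczyk and Oh
\cite{FO}.

Here is the idea of the rest of the proof. The non-tempered joint spectrum of a
quotient of $\SL_3(\R)/\SO(3)$ has two real parameters $(s,t)$, and the Laplace
eigenvalue is proportional to $1-s^2+t^2/3$. So it suffices to put spectral mass on a
hyperbola $s^2-t^2/3=\mathrm{const}$. In Section \ref{sec:atom} we show that this
happens if a Poincar\'e series has poles along such a hyperbola. In Section
\ref{sec:chain} we join infinitely many copies of $\Ga_0$ in a chain. The inverse of
the resulting matrix of Poincar\'e series is close, along a hyperbola, to a multiple
of $B_0^*B_0$ with $B_0$ of Fredholm index one. In Section \ref{sec:proof} we adjust
one parameter for each copy so that such a factorization holds exactly, and the index
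then forces the poles. The operator $B_0$ is familiar from the edge state of the
Su--Schrieffer--Heeger chain \cite{SSH}.

Our groups are infinitely generated, and the eigenfunctions we find are not joint
eigenfunctions. The following therefore remains open.

\begin{que}
Let $\Ga$ be Zariski dense and of infinite covolume in a higher rank simple group
$G$. Can $L^2(\Ga\ba X)$ contain a joint eigenfunction? Can it contain a Laplace
eigenfunction if $\Ga$ is finitely generated, or if $G$ is not locally isomorphic to
$\SL_3(\R)$?
\end{que}

\section{Non-tempered Anosov subgroups}
Fix an Iwasawa decomposition $G=KAN$, with closed positive chamber $\fa^+$, Weyl
group $W$, longest element $w_0$ and half sum of positive roots $\rho$. Let $P=MAN$,
$\F=G/P$ and $o=[K]\in X$, and let $\bar N$ be opposite to $N$. Define
$\mu(g)\in\fa^+$ and $H(g)\in\fa$ by $g\in k_g\exp(\mu(g))K$, with $k_g\in K$, and
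$g\in K\exp(H(g))N$.

Until the end of Section \ref{sec:proof}, $G=\SL_3(\R)$. For
$Y=\op{diag}(y_1,y_2,y_3)\in\fa$ we have $\rho(Y)=y_1-y_3$, and we put
$\varpi(Y)=y_1+y_3$. The simple roots are $(\rho\pm3\varpi)/2$, and $\delta(Y)$
denotes the smaller of their values at $Y$. Using the Hilbert--Schmidt norm, set
$$\ell(g)=\log\|g\|+\log\|g^{-1}\|,\qquad m(g)=\log\|g\|-\log\|g^{-1}\|.$$
These functions are smooth and bi-$K$-invariant, and for $Y\in\fa^+$,
\begin{equation}\label{lm}
(\ell,m)(\exp Y)=(\rho,\varpi)(Y)+O(e^{-2\delta(Y)}).
\end{equation}

A finitely generated subgroup is \emph{Borel Anosov} if
$\delta(\mu(\ga))\ge c|\ga|-C$ for some $c,C>0$. We use the following standard facts
\cite{GW,BPS}. The condition is open among representations. There is a continuous
equivariant map from the Gromov boundary to $\F$ that sends distinct points to
transverse flags. Its image, the limit set, contains all accumulation points of the
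flags $k_\ga P$. Finally, $\mu(\ga\ga')=\mu(\ga)+\mu(\ga')+O(1)$ whenever
$|\ga\ga'|=|\ga|+|\ga'|$.

\begin{prop}\label{base}
There are a Borel Anosov surface group $\Pi<G$ and a finitely generated, free, Zariski
dense subgroup $\Ga_0<\Pi$ such that the series
$\sum_{\ga\in\Ga_0}e^{-(1+s)\ell(\ga)}$ has abscissa of convergence $s_0\in(0,1]$.
\end{prop}

\begin{proof}
Let $(\Sigma,\mathsf g_0)$ be a closed oriented hyperbolic surface, and
$\mathcal K^{1/2}$ a square root of its canonical bundle. By Riemann--Roch,
$\mathcal K^{3/2}$ has a holomorphic section $f\ne0$, which we take to be small. Since
$\Delta_{\mathsf g_0}-2$ is invertible, the implicit function theorem gives a small
solution $u$ of
$$\Delta_{\mathsf g_0}u+1=e^{2u}+2e^{-u}|f|_{\mathsf g_0}^2 .$$
The metric $\mathsf g=e^{2u}\mathsf g_0$ then has curvature
$\mathsf K=-1-2|f|_{\mathsf g}^2$.

Choose a local unit section of $\mathcal K^{-1/2}$, with connection form $i\omega$.
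Its square is a unit vector field; let $\vartheta$ be the dual $(1,0)$-form. In this
frame,
$$d\vartheta=-2i\omega\wedge\vartheta,\quad d\omega=-\tfrac12\mathsf K\,dA,\quad
\vartheta\wedge\bar\vartheta=-2i\,dA,\quad (df-3i\omega f)\wedge\vartheta=0.$$
Thus $\beta=\bar f\bar\vartheta$ satisfies $d\beta=-i\omega\wedge\beta$ and
$\vartheta\wedge\bar\beta=0$. On the real vector bundle $\mathcal K^{-1/2}\oplus\R$,
define a volume preserving connection by
$$D(z,x)=\big(dz+i\omega z+\tfrac12\vartheta\bar z+\beta x,\ \ dx-\Re(\bar\beta z)\big).$$
This does not depend on the frame. By the identities above, the curvature of $D$ sends
$(z,x)$ to
$$\big((i\,d\omega+\tfrac14\vartheta\wedge\bar\vartheta-\tfrac12\beta\wedge\bar\beta)z,\,0\big)
=\big(-\tfrac i2(\mathsf K+1+2|f|^2)z\,dA,\,0\big)=0.$$
For $f=0$ the holonomy is the sum of a Fuchsian representation in $\SL_2(\R)$ and the
trivial one, which is Borel Anosov. So for small $f$ the holonomy identifies
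$\pi_1(\Sigma)$ with a Borel Anosov subgroup $\Pi<G$.

The symmetric part of the connection form is $z\mapsto\frac12\vartheta\bar z$. Hence
parallel transport along a path of length $r$ has operator norm at most $e^{r/2}$, and
so does its inverse. For the base point $p\in\tilde\Sigma$, this gives
\begin{equation}\label{short}
\rho(\mu(\ga))\le d_{\mathsf g}(p,\ga p)\qquad(\ga\in\Pi).
\end{equation}
By Katok's inequality \cite{Ka} and Gauss--Bonnet, the entropy $\mathsf h$ of
$\mathsf g$ satisfies
$\mathsf h^2\op{Area}(\mathsf g)\ge\int|\mathsf K|\,dA>\op{Area}(\mathsf g)$.
So $\mathsf h>1$.

Suppose that $\Pi$ is not Zariski dense. Then a finite index subgroup lies in a
conjugate of $\SO(2,1)$, or preserves a line or a plane. Such a line or plane belongs
to no limit flag, since a surface group fixes no point of its boundary. So the
two-dimensional subquotient carries the largest and the smallest eigenvalue of each
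element. In all cases we obtain an action on $\mathbb H^2$ in which every non-trivial
element is hyperbolic, with translation length at most its $\mathsf g$-length by
\eqref{short}. This action is discrete and faithful, and counting closed geodesics
gives $\mathsf h\le1$, a contradiction.

Let $\Pi'$ be the kernel of a surjection $\Pi\to\mathbb Z$. It is Zariski dense, and
its critical exponent on $(\tilde\Sigma,\mathsf g)$ is $\mathsf h$ because $\Pi/\Pi'$
is amenable \cite{Ro}. Exhaust $\Pi'$ by finitely generated subgroups, which are free.
Their critical exponents tend to $\mathsf h$, since a limit of their Patterson
densities is a conformal density for $\Pi'$. The identity components of their Zariski
closures stabilize to a non-trivial group normalized by $\Pi'$, which must be $G$. By
\eqref{short}, any sufficiently large member $\Ga_0$ has $s_0>0$. The bound $s_0\le1$
follows from volume growth.
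\end{proof}

The following is the case $\mu=\rho$ of \cite[Theorem 1.1]{LWW}.

\begin{thm}[Lutsko--Weich--Wolf]\label{lww}
Let $\Ga<G$ be discrete, and let $s_\Ga$ be the abscissa of convergence of
$\sum_{\ga\in\Ga}e^{-(1+s)\ell(\ga)}$. Then $\max(0,s_\Ga)$ is the least $s\ge0$ such
that $\Re\lambda\in s\op{conv}(W\rho)$ for all $\lambda\in\fa_\C^*$ in the joint
spectrum of $\Ga\ba X$.
\end{thm}

The group $\Ga_0$ is quasiconvex in $\Pi$, hence Borel Anosov. So Theorem
\ref{nontemp} follows. We fix $\Pi$, $\Ga_0$ and $s_0$ from now on.

\section{Poincar\'e series and atoms}\label{sec:atom}
For a discrete torsion-free $\Ga<G$ and a character $\chi:\Ga\to\{\pm1\}$, put
$$Z(z,t)=\sum_{\ga\in\Ga}\chi(\ga)\,e^{-(1+z)\ell(\ga)-it\,m(\ga)}.$$

\begin{prop}\label{atom}
There is $\varepsilon_0>0$, depending only on $s_0$, with the following property. Let
$0<t_*\le\varepsilon_0$, $0<\eta\le\varepsilon_0t_*$ and $s_1=s_0+\eta$. Let
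$z_0\ge s_0$ be such that $z(t):=(z_0^2+t^2/3)^{1/2}<s_1$ on $[-t_*,t_*]$. Suppose that:
\begin{enumerate}
\item $Z(s_1,0)$ converges absolutely;
\item for some $\eta'\in(0,s_0)$ and some continuous nowhere zero function $r$, the
functions
$$z\mapsto Z(z,t)-\frac{r(t)}{z-z(t)},\qquad t\in[-t_*,t_*],$$
continue holomorphically, with a uniform bound, to the rectangles
$z(t)-\eta'\le\Re z\le s_1$, $|\Im z|\le\sqrt{t_*}$.
\end{enumerate}
Then $\|\rho\|^2(1-z_0^2)$ is an eigenvalue of $-\Delta$ of infinite multiplicity in
$L^2(\ker\chi\ba X)$.
\end{prop}

\begin{proof}
Let $\varphi_\lambda$ be the spherical functions, and write
$\hat k(\lambda)=\int_Gk\varphi_\lambda$. Consider the space of $\chi$-equivariant
functions in $L^2(\ker\chi\ba X)$. Let $\varsigma$ be the joint spectral measure on
$\fa^*_\C/W$ of the $\chi$-equivariant Dirac mass at $o$. Since $\dim X=5$, the
operator $(1-\Delta)^{-2}$ maps this mass into $L^2$. So $\varsigma$ is a positive
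measure with $\int(1+|\lambda|)^{-8}d\varsigma<\infty$, and
\begin{equation}\label{pretrace}
\sum_{\ga\in\Ga}\chi(\ga)k(\ga)=\int\hat k\,d\varsigma\qquad(k\in C_c^\infty(K\ba G/K)).
\end{equation}
Unitary parameters satisfy $-\bar\lambda\in W\lambda$. With Theorem \ref{lww}, this
shows that each point of $\op{supp}\varsigma$ is either imaginary, in which case we
put $s=0$, or is represented by
$$\lambda=s\rho+it\varpi,\qquad 0<s\le\min(1,s_1),\quad t\in\R.$$
In the second case the eigenvalue of $-\Delta$ is $\|\rho\|^2(1-s^2+t^2/3)$.

\smallskip\noindent{\bf Test functions.}
For $|t_1|\le t_*/2$ and $\tau\to\infty$, put
$$\Phi(z,t)=z^2-t^2/3-z_0^2-(t-t_1)^2/t_*,$$
$$W_\tau(\ell,m)=\frac1{4\pi^2i}\int_\R\int_{\Re z=s_1}e^{\tau\Phi(z,t)-z\ell-itm}\,dz\,dt.$$
Below, $c>0$ depends only on $s_0$, and implied constants are independent of $\tau$,
$t_1$ and $\lambda$. The function $W_\tau$ is a Gaussian satisfying
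$\iint W_\tau e^{s\ell+itm}d\ell\,dm=e^{\tau\Phi(s,t)}$ and
$$|W_\tau(\ell,m)|\ll\exp\Big(-\tau z_0^2-\frac{\ell^2}{4\tau}-\frac{t_*m^2}{8\tau}\Big).$$
Fix a smooth function $0\le\zeta\le1$, compactly supported in $\{|m|<\ell/3\}$ and
equal to $1$ near $(2s_0,0)$. Put $\zeta_\tau=\zeta(\cdot/\tau)$. Note that
$s_1^2-z_0^2\le3\eta$. Completing the square in $\ell$ gives, for small $\varepsilon_0$:
\begin{equation}\label{tails}
\begin{gathered}
\text{the supremum and the integral of }\max(1,e^{s_1\ell})|W_\tau|\text{ are}\\
O(e^{4\eta\tau})\text{ on }\R^2,\quad\text{and}\quad
O(e^{-ct_*\tau})\text{ on }\{\zeta_\tau\ne1\}.
\end{gathered}
\end{equation}
We apply \eqref{pretrace} to $k_\tau(g)=e^{-\ell(g)}(\zeta_\tau W_\tau)(\ell(g),m(g))$.

\smallskip\noindent{\bf The geometric side.}
By (1) and \eqref{tails}, up to an exponentially small error, the left side is
$$\frac1{4\pi^2i}\int_\R\int_{\Re z=s_1}e^{\tau\Phi(z,t)}Z(z,t)\,dz\,dt.$$
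For $0\le\Re z\le s_1$ we have $\Re\Phi\le3\eta-(\Im z)^2-(t-t_1)^2/t_*$. So we may
restrict to $|t|\le t_*$ and $|\Im z|\le\sqrt{t_*}$, and then move the contour across
the rectangle in (2). Its other three sides contribute exponentially small terms. The
residue gives, uniformly in $t_1$,
\begin{equation}\label{geo}
\sqrt\tau\sum_\ga\chi(\ga)k_\tau(\ga)
=\frac{\sqrt\tau}{2\pi}\int_{-t_*}^{t_*}r(t)e^{-\tau(t-t_1)^2/t_*}dt+o(1)
\to\sqrt{\frac{t_*}{4\pi}}\,r(t_1).
\end{equation}

\smallskip\noindent{\bf The spectral side.}
Let $s_0/2\le s\le1$ and $Y\in\fa^+$. By \cite[Ch.~IV, \S6]{He},
$$e^{(\rho-\lambda)(Y)}\varphi_\lambda(e^Y)=\int_{\bar N}
e^{(\lambda-\rho)(H(e^Y\bar ne^{-Y}))-(\lambda+\rho)(H(\bar n))}\,d\bar n .$$
As $\rho\circ H\ge0$ on $\bar N$, the integrand is bounded by
$e^{-(1+s_0/2)\rho(H(\bar n))}$. If $\|\bar n\|\le e^{\delta(Y)/2}$, then
$H(e^Y\bar ne^{-Y})=O(e^{-\delta(Y)/2})$. Otherwise
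$\rho(H(\bar n))\ge\delta(Y)/2-O(1)$. Since $e^{-(1+s_0/4)\rho\circ H}$ is integrable,
\begin{equation}\label{sph}
e^{(\rho-\lambda)(Y)}\varphi_\lambda(e^Y)
=\mathbf c(\lambda)+O\big((1+|\lambda|)e^{-c\delta(Y)}\big).
\end{equation}
The Gindikin--Karpelevich formula expresses $\mathbf c(\lambda)$ as the product of the
values of the rank one $\mathbf c$-function at $s+it$, $s-it$ and $2s$. So
$\mathbf c(\lambda)$ is bounded and \emph{positive}.

On the support of $k_\tau$ we have $\delta(Y)\ge c\tau$, and the Haar density in
Cartan coordinates is a constant times $e^{2\rho(Y)}(1+O(e^{-c\tau}))$. Hence
\eqref{lm}, \eqref{tails} and \eqref{sph} give, for a constant $C_0>0$,
\begin{equation}\label{err}
\hat k_\tau(\lambda)-C_0\mathbf c(\lambda)e^{\tau\Phi(s,t)}\mathbf 1_{s\ge s_0/2}
\ll(1+|\lambda|)e^{-ct_*\tau}
\end{equation}
on $\op{supp}\varsigma$. For $s<s_0/2$ we have used
$|\varphi_\lambda|\le\varphi_{s_0\rho/2}\ll e^{(s_0/2-1)\ell}$, which gives
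$\hat k_\tau\ll\tau e^{-3s_0^2\tau/4}$.

The left-invariant derivatives of $\ell$ and $m$ of positive order are bounded. So
$|\Delta^jk_\tau|\ll_j e^{-\ell}|W_\tau|$, and the left side of \eqref{err} is also
$O(e^{4\eta\tau}(1+|\lambda|)^{-17})$. For small $\varepsilon_0$, the geometric mean
of the two bounds has exponentially small $\varsigma$-integral.

\smallskip\noindent{\bf Conclusion.}
Put $d\varsigma'=\mathbf c(\lambda)\mathbf 1_{s\ge s_0/2}\,d\varsigma$ and
$u=s^2-t^2/3-z_0^2$. By \eqref{geo}, for large $\tau$ the quantities
$$I_\tau(t_1)=\sqrt\tau\int e^{\tau u-\tau(t-t_1)^2/t_*}\,d\varsigma',\qquad|t_1|\le t_*/2,$$
lie between two positive constants. The upper bound has two consequences in the strip
$|t|\le t_*/2$. First, $u\le0$ on $\op{supp}\varsigma'$. Second, $\varsigma'$ has no
atoms on $\{u=0\}$.

Now integrate the lower bound over $|t_1|\le t_*/4$. The complement of the strip
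contributes at most $e^{-\tau t_*/16}(I_\tau(t_*/2)+I_\tau(-t_*/2))=o(1)$. Thus
$\int_{|t|\le t_*/2}e^{\tau u}d\varsigma'\gg1$. By dominated convergence, the arc
$\{u=0,\ |t|\le t_*/2\}$ has positive $\varsigma$-measure, so $\|\rho\|^2(1-z_0^2)$ is
an eigenvalue. If its eigenspace were finite dimensional, it would be spanned by joint
eigenfunctions, and $\varsigma$ would be atomic on this arc. We have seen that it has
no atoms there.
\end{proof}

\section{Transfer operators on a chain}\label{sec:chain}
\noindent{\bf The phase space.}
Let $\Omega$ be the compact convex set of pairs $x=(Q_1,Q_2)$ of positive semidefinite
$3\times3$ matrices of trace one. For $g\in G$, put $g_{(1)}=g$ and
$g_{(2)}=(g^{-1})^{\mathsf T}$. Let $g$ act on $\Omega$ by
$Q_i\mapsto g_{(i)}Q_ig_{(i)}^{\mathsf T}$, rescaled to trace one. The functions
$$\ell_i(g,x)=\tfrac12\log\op{tr}(g_{(i)}Q_ig_{(i)}^{\mathsf T})\le\log\|g_{(i)}\|$$
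are cocycles. At $x_0=(I/3,I/3)$ we have $\ell_1+\ell_2=\ell(g)-\log3$ and
$\ell_1-\ell_2=m(g)$. We identify the flag $\R p_1\subset p_2^\perp$, where the $p_i$
are unit vectors, with $(p_1p_1^{\mathsf T},p_2p_2^{\mathsf T})\in\Omega$. We call $x$
\emph{transverse} to this flag if $p_2^{\mathsf T}Q_1p_2>0$ and
$p_1^{\mathsf T}Q_2p_1>0$.

Call $x$ \emph{$C$-good for $g$} if $\ell_i(g,x)\ge\log\|g_{(i)}\|-C$ for $i=1,2$.
Such points form a convex set. The Cartan decomposition gives the following facts.
Points uniformly transverse to $k_{g^{-1}}P$ are uniformly good for $g$. On the
$C$-good set, the functions $\ell_i(g,\cdot)$ are $O_C(1)$-Lipschitz, and the map $g$
is within $O_C(e^{-\delta(\mu(g))})$ of the constant map $k_gP$ in the $C^1$-norm.

Let $\mathcal A$ consist of free generators of $\Ga_0$ and their inverses, and write
$g_a=a$ for $a\in\mathcal A$. Let $\mathcal A'=\{b_0^{\pm1},b_1^{\pm1},b_2^{\pm1}\}$ be
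six new letters. Choose six points of $\partial\Pi\smallsetminus\partial\Ga_0$ in
distinct $\Ga_0$-orbits, and call their limit flags $\xi_b$, $b\in\mathcal A'$. Let
$\Omega_b$ be a small closed neighborhood of $\xi_b$ in $\Omega$, and let
$\Omega_\emptyset=\{x_0\}$. For $a\in\mathcal A$, let $\Omega_a$ be the closure of the
union of the sets $\ga\Omega_b$, where $b\in\mathcal A'\cup\{\emptyset\}$ and the
reduced word of $\ga\in\Ga_0$ begins with $a$.

\begin{lem}\label{sets}
If the neighborhoods are small enough, there is $C$ such that the following hold for
every $a\in\mathcal A\cup\mathcal A'\cup\{\emptyset\}$.
\begin{enumerate}
\item $\Omega_a$ is transverse to $\xi_b$ for all $b\in\mathcal A'$ with $b\ne a$.
\item $\Omega_a$ is $C$-good for every $\ga\in\Ga_0$ such that the word $\ga a$ is
reduced.
\end{enumerate}
\end{lem}

\begin{proof}
The compact set $\mathcal D=\{x_0\}\cup\bigcup_{b\in\mathcal A'}\Omega_b$ is transverse
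to the limit set of $\Ga_0$. So it is uniformly good for all $\ga\in\Ga_0$, and
$\ga\mathcal D$ approaches the limit set as $\ga\to\infty$. This leaves finitely many
$\ga$ to consider in (1). For these, $\ga\xi_{b'}$ is transverse to $\xi_b$ unless
$(\ga,b')=(e,b)$, so it is enough to shrink the neighborhoods. For (2), let $x=\ga'y$
with $y\in\mathcal D$ and $\ga\ga'$ reduced. Then
$\ell_i(\ga,x)=\ell_i(\ga\ga',y)-\ell_i(\ga',y)$, and we use the coarse additivity of
$\mu$.
\end{proof}

For $b\in\{b_0,b_1,b_2\}$, fix $p_b\in G$ with $p_bP=\xi_b$ and
$p_bw_0P=\xi_{b^{-1}}$. Given $Y_b\in\fa^+$, put
$g_{b^{\pm1}}=p_b\exp(\pm Y_b)p_b^{-1}$. If the $\delta(Y_b)$ are large, then by Lemma
\ref{sets}(1) we have $g_a\Omega_{a'}\subset\Omega_a$ for every letter $a$ and every
$a'\ne a^{-1}$. Put $\chi(b_2^{\pm1})=-1$, and $\chi=1$ on the other letters.

\smallskip\noindent{\bf Transfer operators.}
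Let $\mathcal B$ be the closure of the smooth functions in
$\bigoplus_a\op{Lip}(\Omega_a)$, where $a$ runs over
$\mathcal A\cup\mathcal A'\cup\{\emptyset\}$. Define $\cL_a=\cL_a(z,t)$ on
$\mathcal B$ by
$$(\cL_af)_{a'}(x)=\chi(a)\,e^{-(1+z)(\ell_1+\ell_2)(g_a,x)-it(\ell_1-\ell_2)(g_a,x)}f_a(g_ax)$$
for $a'\ne a^{-1}$, and $(\cL_af)_{a^{-1}}=0$. Write $f(x_0)$ for $f_\emptyset(x_0)$.
If $w=a_1\cdots a_n$ is a reduced word and $g_w=g_{a_1}\cdots g_{a_n}$, then
\begin{equation}\label{word}
(\cL_{a_n}\cdots\cL_{a_1}1)(x_0)=3^{1+z}\chi(w)\,e^{-(1+z)\ell(g_w)-it\,m(g_w)}.
\end{equation}
If $w$ is not reduced, the left side vanishes. Put $\cL=\sum_{a\in\mathcal A}\cL_a$.
The use of finite words in this way goes back to Lalley \cite{La}.

\begin{lem}\label{rpf}
Near $(z,t)=(s_0,0)\in\C^2$ we have
$$(1-\cL)^{-1}=\frac{h\otimes\nu}{1-\mathsf e}+R,$$
where $\mathsf e\in\C$, $h\in\mathcal B$, $\nu\in\mathcal B^*$ and the operator $R$ are
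holomorphic, and $\nu(h)=1$. At $(s_0,0)$, $h$ is positive, and $\nu$ is a positive
measure on the components indexed by $\mathcal A$. There are constants $\mathsf d>0$
and $\kappa_0\ge0$ such that
\begin{equation}\label{eig}
1-\mathsf e=\mathsf d\,(z-s_0+\kappa_0t^2)+o(|z-s_0|+|t|^2).
\end{equation}
\end{lem}

\begin{proof}
Take $z$ real and $t=0$. On the limit set of $\Ga_0$, $\cL$ is the Ruelle operator of a
H\"older potential on the mixing shift of reduced words. The
Ruelle--Perron--Frobenius theorem \cite[Theorem 2.2]{PP} gives a leading eigenvalue
$\mathsf e$, an eigenmeasure $\nu$, and exponential convergence there. By Lemma
\ref{sets}(2), $\cL^n1\asymp\mathsf e^n$ on all components, and
$$\op{Lip}(\mathsf e^{-n}\cL^nf)\ll e^{-cn}\op{Lip}(f)+\|f\|_\infty .$$
The value $\cL^{2n}f(x)$ only involves values of $\cL^nf$ within $O(e^{-cn})$ of the
limit set. So if $\nu(f)=0$, then $\mathsf e^{-n}\cL^nf$ tends to $0$ exponentially
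fast, first uniformly and then in $\mathcal B$. Hence $\mathsf e$ is a simple dominant
eigenvalue on $\mathcal B$, with a positive eigenfunction $h$. By \eqref{word},
$\mathsf e(s_0,0)=1$. Since $\ell(\ga)\gg|\ga|$, we have
$\mathsf d:=-\partial_z\mathsf e(s_0,0)>0$. Analytic perturbation theory now gives the
formula for $(1-\cL)^{-1}$.

The set $\{\mathsf e=1\}$ is a graph $z=s(t)$. It is the polar set of the Poincar\'e
series of $\Ga_0$. That series is even in $t$, as one sees by replacing $\ga$ with
$\ga^{-1}$. It is therefore real for real $z$ and $t$, and it converges when $t$ is
real and $\Re z>s_0$. So $s(t)=s_0-\kappa_0t^2+O(t^4)$ with $\kappa_0\ge0$.
\end{proof}

\begin{lem}\label{edge}
Let $b\in\{b_0,b_1,b_2\}$. On a fixed neighborhood of $(s_0,0)$,
$$\cL_{b^{\pm1}}=\chi(b)\,e^{-(1+z)\rho(Y_b)\mp it\varpi(Y_b)}M_{b^{\pm1}}(z,t),$$
where $M_{b^{\pm1}}$ is holomorphic and converges uniformly in operator norm as
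$\delta(Y_b)\to\infty$. At $(s_0,0)$, the two numbers
$\mathsf d^{-1}\nu(M_{b^{\pm1}}h)$ are equal, depend continuously on $Y_b$, and tend to
a limit $C_b>0$.
\end{lem}

\begin{proof}
Write $Y_b=\op{diag}(y_1,y_2,y_3)$. The matrices $e^{-y_1}g_b$ and $e^{y_3}g_b^{-1}$
converge to rank one projections. So on compact sets transverse to $\xi_{b^{-1}}$, the
functions $\ell_1(g_b,\cdot)-y_1$ and $\ell_2(g_b,\cdot)+y_3$ converge in $C^1$, and
$g_b$ converges in $C^1$ to the constant $\xi_b$. The same holds for $b^{-1}$, with
$y_1$ and $-y_3$ interchanged. This proves everything except the equality.

The series $\sum_{\ga,\ga'\in\Ga_0}e^{-(1+z)\ell(\ga g_b\ga')}$ does not change when
$b$ is replaced by $b^{-1}$. By \eqref{word} it equals
$\chi(b)3^{-1-z}((1-\cL)^{-1}\cL_b(1-\cL)^{-1}1)(x_0)$ at $t=0$. Comparing the
coefficients of $(z-s_0)^{-2}$ gives the equality.
\end{proof}

\noindent{\bf The chain.}
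Consider the graph with vertex set $\N=\{0,1,\dots\}$ and the following edges. At each
vertex there is a loop for each free generator of $\Ga_0$, and a loop labelled $b_0$.
From $n$ to $n+1$ there are two edges, labelled $b_1$ and $b_2$.

The matrices attached to the edges depend on a small number $J>0$ and a sequence
$V=(V_n)\in[\frac12,3]^\N$. All asymptotic notation now refers to $J\to0$ and is
uniform in $V$. Put
$$\kappa=\kappa_0+\frac1{6s_0},\quad\theta=\sqrt{\log(1/J)},\quad
t_*=\frac{J\theta}\kappa,\quad q=4\kappa t_*^2,\quad\sigma=\frac{it}{2t_*}.$$
Note that $J=o(t_*)$, $q=o(J)$, and $J^2+Jt_*=o(q)$.

Take $\varpi(Y_{b_1})=\theta$ and $\varpi(Y_{b_2})=-\theta$. By Lemma \ref{edge} and the
intermediate value theorem, we can choose $\rho(Y_{b_1})$ and $\rho(Y_{b_2})$, both
comparable to $\log(1/J)$, so that at $(s_0,0)$,
\begin{equation}\label{tune}
\mathsf d^{-1}\nu(\cL_{b_1^{\pm1}}h)=J,\qquad\mathsf d^{-1}\nu(\cL_{b_2^{\pm1}}h)=-J.
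\end{equation}
For the loop $b_0$ at the vertex $n$, define $Y_{b_0}$ by $\varpi(Y_{b_0})=0$ and
$2C_{b_0}e^{-(1+s_0)\rho(Y_{b_0})}=qV_n$. In all cases $\delta(Y_b)\to\infty$.

A path $w$ in the graph spells a word, written from right to left. This gives a matrix
$g_w$ and a sign $\chi(w)$. Let $\mathbf Z=(Z_{nn'})$, where
$$Z_{nn'}(z,t)=\sum_w\chi(w)\,e^{-(1+z)\ell(g_w)-it\,m(g_w)}$$
and $w$ runs over the reduced paths from $n'$ to $n$. For $\N\times\N$ matrices with
scalar or operator entries we use the norm
\begin{equation}\label{norm}
\|A\|=\sum_{d\in\mathbb Z}2^{|d|}\sup_{n-n'=d}\|A_{nn'}\|.
\end{equation}
It is submultiplicative, and for scalar entries it dominates the operator norm on
$\ell^2(\N)$. Let $S$ be the shift, with entries $S_{n+1,n}=1$. We regard sequences as
diagonal matrices. Finally, let
$$\mathcal U=\{(z,t)\in\C^2:\ |z-s_0|<2\sqrt{t_*},\ \Re z>s_0-20q,\ |t|<6t_*\}.$$

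\begin{prop}\label{eff}
Let $J$ be small. There is $\eta\asymp J$ such that the series $Z_{nn'}$ converge
absolutely for $t$ real and $\Re z\ge s_0+\eta$. At such points of $\mathcal U$ we have
$\mathbf Z=C_1T^{-1}$, where $C_1>0$ is a constant and $T$ is holomorphic on
$\mathcal U$. In the norm \eqref{norm},
\begin{equation}\label{T}
T(z,t)=z-s_0+\kappa_0t^2-qV+q\sigma(S-S^*)+o(q+|z-s_0|).
\end{equation}
Moreover, $T(z,t)^{\mathsf T}=T(z,-t)$ and $\overline{T(z,t)}=T(\bar z,-\bar t)$. Each
entry of $T(z,t)$ is continuous in $V$ for the product topology.
\end{prop}

\begin{proof}
Let $\mathbf E$ be the tridiagonal matrix with entries
$$\mathbf E_{n+1,n}=\cL_{b_1}+\cL_{b_2},\quad
\mathbf E_{n,n+1}=\cL_{b_1^{-1}}+\cL_{b_2^{-1}},\quad
\mathbf E_{nn}=\cL_{b_0}+\cL_{b_0^{-1}},$$
the last formed with $V_n$. By Lemma \ref{edge}, $\|\mathbf E\|=O(J)$ on $\mathcal U$.
By \eqref{word},
$$3^{1+z}\mathbf Z=\Big(\sum_{j\ge0}\big((1-\cL)^{-1}\mathbf E\big)^j(1-\cL)^{-1}1\Big)(x_0).$$
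Let $(z,t)\in\mathcal U$ with $t$ real and $\Re z\ge s_0+\eta$. By \eqref{eig},
$\|(1-\cL)^{-1}\|=O(1/\eta)$. So the series converges if $\eta$ is a large constant
times $J$. The same estimate at $(s_0+\eta,0)$, with $\chi$ replaced by $1$, gives
absolute convergence.

Insert the formula of Lemma \ref{rpf}, and group the terms according to the positions
of the factors $h\otimes\nu$. We obtain
$$3^{1+z}\mathbf Z=R_1+U\,T_1^{-1}U',\qquad
T_1=1-\mathsf e-\nu\big(\mathbf E(1-R\mathbf E)^{-1}h\big),$$
where the scalar matrices $R_1$, $U$ and $U'$ are
\begin{gather*}
R_1=((1-R\mathbf E)^{-1}R1)(x_0)=O(1),\\
U=((1-R\mathbf E)^{-1}h)(x_0)=h(x_0)+O(J),\\
U'=\nu((1-\mathbf ER)^{-1}1)=\nu(1)+O(J).
\end{gather*}
All of these are holomorphic on $\mathcal U$, and $T_1=o(1)$ there. Let $C_1$ be the
value of $3^{-1-z}h(x_0)\nu(1)/\mathsf d$ at $(s_0,0)$, and put
$$T=3^{1+z}C_1\,U'^{-1}\big(1+T_1U^{-1}R_1U'^{-1}\big)^{-1}T_1U^{-1}.$$
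Then $\mathbf Z=C_1T^{-1}$ and $T=\mathsf d^{-1}T_1+o(\|T_1\|)$. Also
$T_1=1-\mathsf e-\nu(\mathbf Eh)+O(J^2)$.

By Lemma \ref{edge} and \eqref{tune},
\begin{align*}
\mathsf d^{-1}\nu(\mathbf E_{n+1,n}h)
&=J(e^{-it\theta}-e^{it\theta})+O\big(J|t|+J\log(1/J)\,|z-s_0|\big)\\
&=-q\sigma+o(q+|z-s_0|).
\end{align*}
In the same way, the $(n,n+1)$ entry is $q\sigma$ and the $(n,n)$ entry is $qV_n$, with
the same error. Together with \eqref{eig}, this proves \eqref{T}.

The two symmetries hold for $\mathbf Z$, by reversing paths and by complex conjugation.
They extend to $\mathcal U$ by analytic continuation. Since smooth functions are dense
in $\mathcal B$, the operator $\mathbf E_{nn}$ is strongly continuous in $V_n$. All
inverses above are Neumann series that converge uniformly in $V$, which gives the last
assertion.
\end{proof}

\section{Proof of Main theorem}\label{sec:proof}
Let $\mathfrak A$ be the Banach algebra of series $A(\sigma)=\sum_{j\ge0}A_j\sigma^j$,
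where the $A_j$ are real $\N\times\N$ matrices, with norm $\sum_j2^j\|A_j\|$. Put
$A^\sharp(\sigma)=A(-\sigma)^{\mathsf T}$, and
$$B_0=S^*+\sigma,\qquad B_0^\sharp=S-\sigma .$$
The next lemma says that a diagonal correction is enough to preserve the factorized
form $B_0^\sharp B_0$ to first order.

\begin{lem}\label{div}
There is a bounded linear map $\mathsf D:A\mapsto(F,v)$ from
$\{A\in\mathfrak A:A^\sharp=A\}$ to $\mathfrak A\times\ell^\infty(\N,\R)$ such that
$$A=B_0^\sharp F+F^\sharp B_0+v .$$
Each coefficient of $F$ and $v$ depends on finitely many coefficients of $A$.
\end{lem}

\begin{proof}
Encode $A$ by the formal series $A(x,y,\sigma)=\sum(A_j)_{nn'}x^ny^{n'}\sigma^j$. Left
multiplication by $B_0^\sharp$ becomes multiplication by $x-\sigma$. Right
multiplication by $B_0$ becomes multiplication by $y+\sigma$. We divide by these two
polynomials.

Give $x^ny^{n'}\sigma^j$ the weight $p=j+|n-n'|$. If $p\ge2$, replace one factor at a
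time as follows.
\begin{itemize}
\item If $j\ge1$ and $n\ne n'$, replace $\sigma$ by $x$ when $n<n'$, and by $-y$ when
$n>n'$. This lowers the weight by two.
\item If $n=n'$, replace $\sigma$ by $x$. If $j=0$, replace $x$ by $\sigma$ when
$n>n'$, and $y$ by $-\sigma$ when $n<n'$. This keeps the weight and leads to the first
case.
\end{itemize}
If $p=1$, at most one such replacement gives $\pm\sigma(xy)^k$.

Each replacement changes the monomial by $x-\sigma$ or $y+\sigma$ times a signed
monomial of weight $p-1$. The rule preserves total degree, and it depends only on $j$
and $n-n'$. So the terms of $A$ with given $j$ and $n-n'$, if their coefficients are
bounded by $1$, contribute $O(2^p)$ to the norms of the quotients, and at most $1$ to
the supremum norm of the remainder. We therefore get
$$A=(x-\sigma)F_1+(y+\sigma)F_2+v(xy)+\sigma v'(xy),$$
where $F_1,F_2\in\mathfrak A$ and $v\in\ell^\infty$ depend on $A$ in the required way.

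The condition $A^\sharp=A$ means $A(x,y,\sigma)=A(y,x,-\sigma)$. So
$A(\sigma,-\sigma,\sigma)=v(-\sigma^2)+\sigma v'(-\sigma^2)$ is even in $\sigma$, and
$v'=0$. Averaging the identity with its image under $\sharp$, we may take
$F=(F_1+F_2^\sharp)/2$.
\end{proof}

Put $z_0=s_0+2q$ and $z(t)=(z_0^2+t^2/3)^{1/2}$. Let $V^\circ=(2,1,1,\dots)$.

\begin{prop}\label{fact}
For small $J$, there are $V=V^\circ+o(1)$ and $B=B_0+o(1)\in\mathfrak A$ such that
$T(z(t),t)=q\,B^\sharp(\sigma)B(\sigma)$ for $|\sigma|\le2$.
\end{prop}

\begin{proof}
For $|\sigma|<3$ we have $(z(t),t)\in\mathcal U$ and
$$z(t)-s_0+\kappa_0t^2=2q+\kappa t^2+o(q)=q(2-\sigma^2+o(1)).$$
Also $2-V^\circ=SS^*$ and $B_0^\sharp B_0=SS^*+\sigma(S-S^*)-\sigma^2$. So for
$V=V^\circ+v$ with $\|v\|_\infty\le\frac12$, formula \eqref{T} reads
$$q^{-1}T(z(t),t)=B_0^\sharp B_0-v+\mathcal E_v(\sigma),$$
with $\mathcal E_v=o(1)$ on $|\sigma|<3$. By Cauchy's estimates and the symmetries of
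$T$, we have $\mathcal E_v=\mathcal E_v^\sharp\in\mathfrak A$, with norm $o(1)$
uniformly in $v$. Its coefficients are continuous in $v$ for the product topology.

Since $F^\sharp F$ is quadratic in $F$, the map
$$(F,v)\mapsto\mathsf D(\mathcal E_v-F^\sharp F)$$
preserves a closed ball of radius $o(1)$ in $\mathfrak A\times\ell^\infty$. This ball
is convex, and compact for coefficientwise convergence. The map is continuous in that
topology, by the last assertion of Lemma \ref{div} and the uniform decay of the entries
away from the diagonal. The Schauder--Tychonoff theorem gives a fixed point. There,
$\mathcal E_v-v=B_0^\sharp F+F^\sharp B_0+F^\sharp F$, so we can take $B=B_0+F$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Take $J$ small, and $V$ as in Proposition \ref{fact}. Let $\tilde\Ga$ be the group of
matrices $g_w$, where $w$ is a closed path at the vertex $0$. Since
$Z_{00}(s_0+\eta,0)$ converges absolutely, only finitely many reduced closed paths have
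$g_w$ in a given compact set. Hence $\tilde\Ga$ is discrete and isomorphic to the
fundamental group of the graph, which is free of infinite rank. So $\chi$ is a
character of $\tilde\Ga$, with Poincar\'e series $Z_{00}$.

We check the hypotheses of Proposition \ref{atom}. We have $t_*\to0$, $\eta/t_*\to0$
and $z(t)-s_0=O(q)=o(\eta)$, so only (2) remains. Let $t\in[-t_*,t_*]$. Then $\sigma$
is imaginary, $|\sigma|\le\frac12$, and $B_0^\sharp=B_0^*$ on $\ell^2(\N)$. Put
$u=(z-z(t))/q$. By \eqref{T},
$$q^{-1}T(z,t)=u+B_0^*B_0+o(1+|u|).$$
The kernel of $B_0$ is spanned by the unit vector
$f=\sqrt{1-|\sigma|^2}\,((-\sigma)^n)_{n\ge0}$. Since $B_0B_0^*\ge\frac14$, the
spectrum of $B_0^*B_0$ on $f^\perp$ lies in $[\frac14,\frac94]$. So $T$ is invertible,
with $\|T^{-1}\|=O(1/q)$ on $\ell^2(\N)$, at all points of $\mathcal U$ where
$\Re u\ge-\frac18$ and $|u|\ge\frac18$.

On the disc $|u|\le\frac18$, the compression of $q^{-1}T$ to $f^\perp$ has bounded
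inverse. Its Schur complement is a holomorphic scalar function $u+o(1)$. By Rouch\'e's
theorem, this function has exactly one zero in the disc, and the zero is simple.

Now $\|B(\sigma)-S^*\|<1$ on $\ell^2(\N)$. So $B(\sigma)$ is Fredholm of index one, and
has a non-zero kernel. By Proposition \ref{fact}, the zero is therefore \emph{exactly}
at $u=0$. It follows that
$$Z_{00}(z,t)=C_1(T^{-1})_{00}=\frac{r(t)}{z-z(t)}+O(1/q),\qquad
r(t)=C_1\big(1-|\sigma|^2+o(1)\big),$$
with a holomorphic remainder. The residue $r$ is continuous, being a contour integral.
This is (2), with $\eta'=q/8$.

Let $\Ga=\ker\chi$. It contains $\Ga_0$, so it is Zariski dense. It is free of infinite
rank, so it is not a lattice. By Proposition \ref{atom}, $E=\|\rho\|^2(1-z_0^2)$ is an
eigenvalue of infinite multiplicity in $L^2(\Ga\ba X)$. In particular
$E>\lambda_0(\Ga\ba X)$. By Theorem \ref{lww},
$$\lambda_0(\Ga\ba X)\ge\|\rho\|^2\big(1-(s_0+\eta)^2\big)\ge E-3\eta\|\rho\|^2,$$
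and $3\eta\|\rho\|^2<\varepsilon$ for small $J$. \qed

\section{Positive eigenfunctions without Zariski density}
Now let $G$ be any non-compact connected semisimple real algebraic group. For
$\psi\in\fa^*$, a \emph{$(\Ga,\psi)$-conformal density} is a family $(\nu_x)_{x\in X}$
of non-zero finite measures on $\F$ such that
$$\ga_*\nu_x=\nu_{\ga x},\qquad d\nu_{go}(kP)=e^{-\psi(H(g^{-1}k))}d\nu_o(kP).$$
Its total mass $E_\nu(x)=|\nu_x|$ is a positive eigenfunction on $\Ga\ba X$. Its
Bowen--Margulis--Sullivan (BMS) measure on $\Ga\ba G/M$ is induced by
$d\nu_{go}(gP)\,d\nu_{go}(gw_0P)\,da$ in Hopf coordinates. The group $A$ scales this
measure by a character, so it is $A$-invariant when it is finite. We use three known
results.
\begin{itemize}
\item[(a)] For any $\Ga$, a positive eigenfunction in $L^2(\Ga\ba X)$ has the form
$E_\nu$ (\cite{EO}; see \cite[Theorem 2.3]{EFLO}).
\item[(b)] A Zariski dense discrete subgroup with a finite BMS measure is commensurable
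with a product as in (2) below \cite{FL}.
\item[(c)] If a Zariski dense discrete subgroup has a $(\Ga,\psi)$-conformal density,
then $\psi$ dominates its growth indicator \cite{Qu}.
\end{itemize}

\begin{thm}\label{general}
Let $\Ga<G$ be discrete and torsion-free, and let $L$ be the identity component of its
Zariski closure. Then $L^2(\Ga\ba X)$ contains a positive eigenfunction if and only if,
after conjugating $\Ga$, the following hold.
\begin{enumerate}
\item $L$ is reductive with compact center, is stable under the Cartan involution, and
contains $A$.
\item The quotient of $L$ by its largest compact normal subgroup is a product
$L_0\times\dots\times L_k$, in which the image of $\Ga\cap L$ is commensurable with a
product $\Ga^{(0)}\times\dots\times\Ga^{(k)}$. Here $\Ga^{(0)}$ is a lattice in $L_0$.
For $i\ge1$, $L_i$ has rank one and $\Ga^{(i)}<L_i$ has finite BMS measure.
\item The Weyl group of $L$ contains $w_0$, and $\langle\psi_L-\rho,\alpha\rangle>0$ for
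every positive root $\alpha$ of $G$.
\end{enumerate}
Here $\psi_L\in\fa^*$ is the growth indicator of the product in (2). It equals
$2\rho_{L_0}$ on the factor $L_0$. On the positive ray of $L_i$, it is the critical
exponent of $\Ga^{(i)}$ times the length.
\end{thm}

\begin{proof}
Positive $L^2$-eigenfunctions can be lifted to finite covers, and summed over their
fibers. So we may pass to finite index subgroups and assume $\Ga<L$. Suppose that
$\phi\in L^2(\Ga\ba X)$ is a positive eigenfunction.

\smallskip\noindent{\bf Step 1: $\Ga$ lies in no proper parabolic subgroup.}
Otherwise the gradient $\mathsf Z$ of some Busemann function descends to $\Ga\ba X$.
The tensor $\nabla\mathsf Z$ is bounded, symmetric and non-negative, with constant
trace $c>0$. Rellich's identity says that the divergence of
$$(\mathsf Z\phi)\nabla\phi-\tfrac12(|\nabla\phi|^2-\lambda_0\phi^2)\mathsf Z$$
is $\langle\nabla_{\nabla\phi}\mathsf Z,\nabla\phi\rangle-\frac c2(|\nabla\phi|^2-\lambda_0\phi^2)$.
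The field and its divergence are integrable, so by completeness the divergence has
integral zero. Hence $\nabla_{\nabla\phi}\mathsf Z=0$.

Bochner's formula now gives
$\Delta(\mathsf Z\phi)-\mathsf Z\Delta\phi=2\op{div}(\nabla_{\nabla\phi}\mathsf Z)=0$.
So $\mathsf Z\phi=a\phi$ for a constant $a$. The function
$\op{div}(\phi^2\mathsf Z)=(2a+c)\phi^2$ has integral zero, so $a=-c/2$. Thus the flow
of $\mathsf Z$ preserves the finite measure $\phi^2dx$, while $\phi$ decays
exponentially along every orbit. This contradicts Poincar\'e recurrence.

By \cite{BT}, $L$ is therefore reductive with compact center. After conjugation it is
stable under the Cartan involution, and $A\cap L$ is a maximal connected split torus of
$L$.

\smallskip\noindent{\bf Step 2: recurrence.}
By (a), $\phi=E_\nu$ for a $(\Ga,\psi)$-conformal density $\nu$. The measure
$dx\,d\nu_x\,d\nu_x$ on $\Ga\ba(X\times\F\times\F)$ has finite mass $\|\phi\|_2^2$. For
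$w\in W$, the triples whose two flags lie in $G(P,wP)$ can be written, uniquely up to
$M$, as
$$(gno,\,gP,\,gwP),\qquad g\in G,\quad n\in N\cap w\bar Nw^{-1}.$$
For $a\in A$, the map $(g,n)\mapsto(ga,n)$ commutes with $\Ga$ and fixes both flags. It
multiplies $dx$, and each of the two densities, by a constant. So it preserves our
finite measure.

Apply Poincar\'e recurrence. For $\nu_o$-almost every $\xi$, and every $Y$ in a
countable dense subset of $\op{int}\fa^+$, there are $g\in G$ with $gP=\xi$, and
$\ga_j\in\Ga$ and $t_j\to\infty$, such that
\begin{equation}\label{rec}
\sup_j d\big(\ga_jo,\,g\exp(t_jY)o\big)<\infty .
\end{equation}
Then $\mu(\ga_j)=t_jY+O(1)$. Since $\mu(L)\subset W\log(A\cap L)$, this forces
$A\subset L$, which proves (1). Moreover $k_{\ga_j}P\to\xi$, and
$\ga_j\in(K\cap L)AK$. So $\nu_o$ is carried by the finitely many compact orbits
$LwP=(K\cap L)wP$, $w\in W$.

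Restrict $\nu$ to one of these orbits with positive mass. This only decreases $E_\nu$.
After conjugating by an element of $W$, we may assume that the orbit is $\F_L=LP/P$,
the Furstenberg boundary of $L$.

\smallskip\noindent{\bf Step 3: unfolding.}
Let $\nu$ be any $(\Ga,\psi)$-conformal density carried by $\F_L$. Let $w_L$ be the
longest element of the Weyl group of $L$, and $\F_L^{(2)}=L(P,w_LP)$. Parametrize
$X\times\F_L^{(2)}$ by $(gno,gP,gw_LP)$, with $g\in L$ and $n\in N$. For a suitable Haar
measure on $N$, this gives
\begin{equation}\label{unfold}
\int_{\Ga\ba X}(\nu_x\otimes\nu_x)(\F_L^{(2)})\,dx
=|\mathsf m_L|\int_Ne^{-\psi(H(n^{-1}w_L))}\,dn,
\end{equation}
where $\mathsf m_L$ is the BMS measure of $\nu$ formed in $L$. This is an exact form of
the smearing inequality used in \cite{EO,EFLO}. The support of $\nu_o$ is Zariski dense
in $\F_L$, so $\mathsf m_L\ne0$.

The integrand on the right is left invariant under $N\cap w_LNw_L^{-1}$. So that
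integral is infinite unless $w_L=w_0$. If $w_L=w_0$, it is the Gindikin--Karpelevich
integral, which is finite exactly when $\langle\psi-\rho,\alpha\rangle>0$ for all
positive roots $\alpha$ \cite[Ch.~IV, \S6]{He}.

For the density of Step 2, the left side of \eqref{unfold} is at most $\|\phi\|_2^2$.
So $\mathsf m_L$ is finite, and (b), applied in the quotient of $L$, gives (2). We also
get (3), with $\psi$ in place of $\psi_L$.

By (c), $\psi\ge\psi_L$ on $\fa^+$. On the other hand, the shadow of a ball of fixed
radius about $\ga o$ has $\nu_o$-measure $O(e^{-\psi(\mu(\ga))})$. By \eqref{rec} and
the Borel--Cantelli lemma, $\sum e^{-\psi(\mu(\ga))}$ diverges when $\mu(\ga)$ is
restricted to any open cone containing $Y$. Hence $\psi(Y)\le\psi_L(Y)$ for a dense set
of $Y\in\fa^+$. So $\psi=\psi_L$.

\smallskip\noindent{\bf Step 4: the converse.}
Assume (1)--(3). We may suppose that the image of $\Ga$ lies in the product in (2).
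Take the Lebesgue density for $L_0$ and the Patterson--Sullivan densities of the other
factors. Their product defines a $(\Ga,\psi_L)$-conformal density $\nu$ on $\F_L$, and
$\mathsf m_L$ is finite. The rank one densities have no atoms, so $\F_L^{(2)}$ is
conull. Then \eqref{unfold} and (3) give $\|E_\nu\|_2<\infty$.
\end{proof}

For example, let $\Ga$ be a lattice in $\SO^\circ(n,q)<\SO^\circ(p,q)$, where
$2\le q<n<p$. The $i$-th coordinate of $\psi_L-\rho$ is $n-(p-q)/2-i$. So there is a
positive $L^2$-eigenfunction when $2n>p+q$, although the volume is infinite. For
$n=p-1$ it comes from the discrete series of a hyperboloid; cf.\ \cite{FJ}.

\medskip
\noindent{\bf Proof of Theorem \ref{split}.}
If the volume is finite, the constant function $1$ is a positive $L^2$-eigenfunction.
Conversely, assume (1)--(3) of Theorem \ref{general}. In each simple factor of $G$ the
root system is reduced, and all roots have the same multiplicity $d\in\{1,2\}$. Let
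$\alpha$ be a simple root of $L$, with root space $\mathfrak l_\alpha$. By (3),
$$2d\ge2\dim\mathfrak l_\alpha\ge\psi_L(\alpha^\vee)>\rho(\alpha^\vee)
=d\cdot\op{ht}(\alpha^\vee),$$
where $\op{ht}$ is the height among the coroots of $G$. So $\alpha$ is a simple root of
$G$, and $\dim\mathfrak l_\alpha=d$. By (1), $L$ has as many simple roots as $G$. Hence
the Lie algebra of $L$ contains the root spaces of all simple roots of $G$ and of their
negatives. So $L=G$. As $G$ has no rank one factors, (2) says that $\Ga$ is a lattice.
\qed

\end{document}
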